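\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathcal{K}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\spr}{spr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{The Lieb--Schultz--Mattis gap bound without continuous symmetry,\\
with applications to symmetry-protected phases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a translation-invariant ring of $L$ quantum spins with finite-range interactions has spectral gap $O(1/L)$ whenever each site carries a nontrivial projective representation of a symmetry group. The group is arbitrary and may contain antiunitary elements, so the theorem covers half-odd-integer spins with only $\Z_2\times\Z_2$ or time-reversal symmetry. The order $1/L$ is optimal. It is the order obtained by Lieb, Schultz and Mattis using a continuous symmetry, whereas the existing theorems for discrete symmetries give no rate. The same bound holds for the minimum gap along any symmetric path from the trivial phase to the cluster phase.
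\end{abstract}

\section{Introduction}

\subsection{Overview}
Symmetry can force a many-body Hamiltonian to have low-lying excitations, whatever the values of its couplings. The first theorem of this kind is due to Lieb, Schultz and Mattis (LSM) \cite{LSM}, who showed that the two lowest eigenvalues of the spin-$\frac12$ Heisenberg antiferromagnet on a ring of $L$ sites differ by $O(1/L)$. Their trial state is obtained by rotating the spin at site $x$ through the angle $2\pi x/L$. This construction needs a continuous group of symmetries.

The obstruction to a unique gapped ground state is now known to be more general. It is present as soon as the Hamiltonian is translation invariant and some group, possibly finite, acts projectively on each site \cite{CGW,WPVZ,OT,OTT}. The basic examples are half-odd-integer spin chains that are invariant under the $\pi$-rotations about three orthogonal axes, or under time reversal. Such a symmetry cannot be applied gradually. The available proofs instead exclude a gap on the infinite chain, and they leave open whether the finite-size bound of LSM survives.

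In this paper we show that it does. Theorem \ref{thm:main} bounds the gap on a ring of $L$ sites by $Cr^2\kappa/L$, where $r$ and $\kappa$ are the range and strength of the interaction and $C$ is an absolute constant. The theorem concerns one ring at a time, and it applies to every nontrivial projective representation, unitary or antiunitary. The order $1/L$ cannot be improved (see Example \ref{ex:xx}).

The proof has three steps. First, the ground state energy of any ring is at least the energy per period of its covering rings, up to an error inversely proportional to its length (Theorem \ref{thm:cover}). Second, Temple's inequality applied on the covers shows that in a ground state with gap $\Delta$, regions at distance much greater than $1/\Delta$ are nearly independent in trace norm (Theorem \ref{thm:split}). Third, a translation-invariant state with this property can be cut and spliced into a symmetric pure state on $L-1$ sites. A nontrivial projective representation does not admit symmetric pure states on both $L$ and $L-1$ sites.

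\subsection{Lieb--Schultz--Mattis theorems}
Under a $U(1)$ symmetry, the LSM argument was extended to all half-odd-integer spins in \cite{AL} and to non-integer fillings in \cite{OYA}. On a cylinder of length $L$ with an odd number $W$ of sites per layer it gives the bound $O(W/L)$ \cite{Affleck88}. Hastings \cite{Hastings04} and Nachtergaele and Sims \cite{NS} obtained $O(\log L/L)$ in higher dimensions. All of these arguments use a continuous twist.

The extension to discrete symmetries was predicted by Chen, Gu and Wen \cite{CGW}, and an argument for matrix product states was given by Watanabe, Po, Vishwanath and Zaletel \cite{WPVZ}. Ogata and Tasaki \cite{OT} proved that the infinite chain has no unique gapped ground state under $\Z_2\times\Z_2$ or time-reversal symmetry. Ogata, Tachikawa and Tasaki \cite{OTT} treated general projective representations; see also \cite{KS}. These are the results closest to ours. They rest on the split property, which Matsui \cite{Matsui} derived from the area law \cite{Hastings07}. For a fixed interaction, a compactness argument then shows that the gap of the ring tends to zero as $L\to\infty$ \cite{Tasaki}, but it yields no rate. Tasaki's review \cite[Section 1]{Tasaki} points out this contrast: the twist gives information about low-energy excitations, while the discrete theorem has been proved only as a no-go statement. A finite-size argument of Yao and Oshikawa \cite{YO} assumes that the gap persists under a twisted boundary condition. We know of no published rate for general chains with only a discrete symmetry.

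Standard tools do not directly reach the scale $1/L$. Exponential clustering \cite{HK} sets in at distance $1/\Delta$, but it controls only products of observables. Passing to the trace norm costs a factor that is exponential in the entanglement, and the area law of \cite{AKLV} bounds the entanglement by $1/\Delta$ up to logarithms. Combining the two therefore calls for distances of order $\Delta^{-2}$. Our proof uses neither an area law nor a Lieb--Robinson bound.

\subsection{Organization}
Section \ref{sec:setup} fixes notation and recalls three classical lemmas. Section \ref{sec:results} states the gap bound and the two general theorems behind it, followed by examples. Section \ref{sec:app} gives applications to cylinders and to transitions between symmetry-protected phases. The proofs of the theorems are in Section \ref{sec:appendix}.

\section{Setup and notation}\label{sec:setup}
All Hilbert spaces are finite dimensional. We write $\|\cdot\|$, $\|\cdot\|_1$ and $\|\cdot\|_2$ for the operator, trace and Hilbert--Schmidt norms, and $\Ad V(\rho)=V\rho V^*$. The eigenvalues of a Hermitian operator $H$, counted with multiplicity, are $\lambda_1(H)\le\lambda_2(H)\le\cdots$. Its \emph{gap} is $\Delta(H):=\lambda_2(H)-\lambda_1(H)$, so $\Delta(H)>0$ exactly when the ground state is unique. A unit vector is identified with its pure state. Subscripts denote marginals, and juxtaposition of systems denotes their tensor product.

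\begin{definition}
An operator on a tensor product $\K_1\otimes\dots\otimes\K_m$ has \emph{strength at most $\kappa$} if it is a finite sum $\sum_a c_a\,O_{a,1}\otimes\dots\otimes O_{a,m}$ with $c_a\ge0$, $\sum_a c_a\le\kappa$ and $\|O_{a,i}\|\le1$. Let $1\le r<L$ and $\kappa>0$. A Hamiltonian on the ring $\bigotimes_{x\in\Z/L\Z}\K$ is \emph{$(r,\kappa)$-local} if it equals $\sum_x h_x$, where $h_x$ is Hermitian, acts on the sites $x,\dots,x+r$, and has strength at most $\kappa$.
\end{definition}

An \emph{arc} is a nonempty set of consecutive sites. Two disjoint arcs are \emph{$\ell$-separated} if there are at least $\ell$ sites between them on each side.

A \emph{projective representation} of a group $\Gamma$ on $\K$ assigns to each $g\in\Gamma$ a unitary or antiunitary operator $u_g$ such that $u_gu_{g'}=\omega(g,g')u_{gg'}$ for some phases $\omega(g,g')$. It is \emph{nontrivial} if there are no phases $c_g$ for which $g\mapsto c_gu_g$ is a homomorphism.

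\begin{lemma}[Temple's inequality; \cite{Temple,Kato}]\label{lem:temple}
Let $K$ be Hermitian, let $w$ be a unit vector, and put $m=\langle w,Kw\rangle$. If $m<b\le\lambda_2(K)$, then $\lambda_1(K)\ge m-\|(K-m)w\|^2/(b-m)$.
\end{lemma}

The \emph{Bures distance} between states is $d_B(\rho,\sigma)=(2-2\|\sqrt\rho\sqrt\sigma\|_1)^{1/2}$. We write $\rho\approx_\delta\sigma$ when $d_B(\rho,\sigma)\le\delta$. For a pure state $\chi$,
\begin{equation}\label{eq:pure}
d_B(\rho,\chi)^2=2-2\langle\chi,\rho\chi\rangle^{1/2}.
\end{equation}

\begin{lemma}[\cite{Uhlmann}; see \cite{Watrous}, Chapter 3]\label{lem:uhlmann}
The Bures distance is a metric, does not increase under quantum channels, and satisfies $d_B(\rho,\sigma)^2\le\|\rho-\sigma\|_1$. If $\phi\in S\otimes T$ and $\chi\in S\otimes T'$ are unit vectors and $\dim T\le\dim T'$, then $d_B(\phi_S,\chi_S)$ is the minimum of $\|V\phi-\chi\|$ over isometries $V\colon T\to T'$.
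\end{lemma}

We enlarge $T'$ without comment when needed. Applying the lemma to a purification of a state $\sigma_{ST}$ gives the following consequence:
\begin{equation}\label{eq:factor}
\sigma_S\approx_\delta\chi\ \text{ with $\chi$ pure}\quad\Longrightarrow\quad \sigma_{ST}\approx_\delta\chi\otimes\gamma\ \text{ for some state $\gamma$ on $T$}.
\end{equation}

\begin{lemma}[Vesentini; \cite{Vesentini}]\label{lem:ves}
If $T(z)$ is an entire function with values in square matrices, then the logarithm of its spectral radius, $\log\spr T(z)$, is subharmonic or identically $-\infty$.
\end{lemma}

\begin{remark}[Strength]
An operator on $r+1$ sites of dimension $d$ has strength at most $d^{r+1}$ times its norm, as one sees by expanding it in an orthogonal basis of product unitaries. Thus every finite-range translation-invariant interaction is $(r,\kappa)$-local with $r$ and $\kappa$ independent of $L$.
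\end{remark}

\section{Results}\label{sec:results}

\subsection{Results for rings with projective symmetry}
Throughout the paper $C_*:=3\cdot10^{11}$. We have not tried to optimize this constant.

\begin{theorem}[LSM bound for arbitrary projective symmetries]\label{thm:main}
Let $u$ be a nontrivial projective representation of a group $\Gamma$ on $\K$. Let $H$ be an $(r,\kappa)$-local Hamiltonian on a ring of $L$ sites which commutes with translation by one site and with $u_g^{\otimes L}$ for every $g\in\Gamma$. Then
\begin{equation}\label{eq:main}
\Delta(H)\le C_*\,\frac{r^2\kappa}{L}.
\end{equation}
\end{theorem}

\begin{remark}
The bound depends neither on $\Gamma$ nor on $\dim\K$, and the interaction may vary with $L$. No assumption is made about rings of other lengths or about other boundary conditions.
\end{remark}

\begin{remark}
Unlike the twist argument, our proof does not exhibit the excited state or determine its momentum. Nor does it distinguish a critical chain from one with a spontaneously broken symmetry. Both are compatible with the hypotheses.
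\end{remark}

\subsection{Results for general chains}
The next two theorems involve no symmetry. Consider sites $\K_x$ of arbitrary, possibly different, dimensions, arranged on a path or a cycle. A \emph{$\kappa$-chain} is a Hamiltonian $\sum_xv_x+\sum_xh_x$ in which $v_x$ is any Hermitian operator on $\K_x$, and the bond term $h_x$ is a Hermitian operator on $\K_x\otimes\K_{x+1}$ of strength at most $\kappa$. No bound on $\|v_x\|$ is assumed.

\begin{theorem}[Decoupling at distance $1/\Delta$]\label{thm:split}
Let $H$ have gap $\Delta>0$ and ground state $\psi$.
\begin{enumerate}
\item[(a)] Suppose that $H$ is a $\kappa$-chain on the path $0,1,\dots,n$, with $n\ge20$ even, and let $A$ and $C$ be the two end sites. Then
\[
\|\psi_{AC}-\psi_A\otimes\psi_C\|_1\le51\Big(\frac{\kappa}{n\Delta}\Big)^{1/2}.
\]
\item[(b)] Suppose that $H$ is $(r,\kappa)$-local on a ring, and let $A$ and $C$ be $\ell$-separated arcs with $\ell\ge20r$. Then
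\[
\|\psi_{AC}-\psi_A\otimes\psi_C\|_1\le75\Big(\frac{r^2\kappa}{\ell\Delta}\Big)^{1/2}.
\]
\end{enumerate}
\end{theorem}

Given a $\kappa$-chain $H$ on a cycle of $n$ sites, its \emph{$q$-fold cover} $H^{(q)}$ is the $\kappa$-chain on a cycle of $qn$ sites obtained by repeating the data $(\K_x,v_x,h_x)$ with period $n$.

\begin{theorem}[Comparison with covers]\label{thm:cover}
Let $H$ be a $\kappa$-chain on a cycle of $n$ sites, with $n\ge20$ even. If $\lambda_1(H^{(q)})\ge qE$ for all $q\ge2$, then
\[
\lambda_1(H)\ge E-\frac{40\kappa}{n}.
\]
\end{theorem}

\begin{remark}
Cutting one bond per period and applying Weyl's inequality gives only an error of order $\kappa$. The order $\kappa/n$ is that of the Casimir energy of a conformally invariant chain \cite{BCN,Affleck86}. We obtain it by continuing the quantum transfer matrix \cite{Suzuki} to complex inverse temperature.
\end{remark}

\subsection{Two examples}
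Let $S^1,S^2,S^3$ be the spin operators for a half-odd-integer spin $S$.

\begin{example}[Fully anisotropic exchange]\label{ex:xyz}
The rotations $e^{i\pi S^1}$ and $e^{i\pi S^3}$ anticommute, so they define a nontrivial projective representation of $\Z_2\times\Z_2$. Time reversal is an antiunitary $\theta$ with $\theta^2=-1$, so it defines a nontrivial projective representation of $\Z_2$. Consider
\[
H=\sum_x\sum_{k=1}^r\sum_{i,j=1}^3J^{ij}_k\,S^i_xS^j_{x+k}
\]
with real couplings. This family contains the XYZ chain with further-neighbour and Dzyaloshinskii--Moriya terms, and in general it has no continuous symmetry. It is invariant under time reversal, so \eqref{eq:main} holds with $\kappa=S^2\sum_{k,i,j}|J_k^{ij}|$. If each matrix $J_k$ is diagonal, one may also add a multiple of $\sum_xS^1_xS^2_{x+1}S^3_{x+2}$. This breaks time reversal but preserves $\Z_2\times\Z_2$, and the gap is again $O(1/L)$.\hfill$\blacktriangle$
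\end{example}

\begin{example}[Optimality]\label{ex:xx}
The chain $H=\sum_x(S^1_xS^1_{x+1}+S^2_xS^2_{x+1})$ with $S=\frac12$ has both of these symmetries, with $r=1$ and $\kappa=\frac12$. Let $L\ge4$ be even. By the free-fermion solution \cite{LSM}, the lowest energy with $m$ up spins is $-\sin(\pi m/L)/\sin(\pi/L)$, and the first excitation within the sector $m=L/2$ costs $2\sin(\pi/L)$. Hence $\Delta(H)=\tan(\pi/(2L))\ge\pi r^2\kappa/L$. Only the numerical constant in \eqref{eq:main} can therefore be improved when $r=1$.\hfill$\blacktriangle$
\end{example}

\section{Applications}\label{sec:app}

\subsection{Cylinders and thin tori}
Since \eqref{eq:main} is linear in $\kappa$ and does not involve the local dimension, the bound of \cite{Affleck88} extends to discrete symmetries.

\begin{corollary}
Place a half-odd-integer spin at each point of $(\Z/L\Z)\times V$, where $W=|V|$ is odd. Suppose that $H=\sum_xh_x$, where $h_x$ is Hermitian, acts on the layers $x,\dots,x+r$, and has strength at most $JW$. If $H$ is invariant under translation by one layer, and under $\Z_2\times\Z_2$ or time reversal, then $\Delta(H)\le C_*r^2JW/L$.
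\end{corollary}

Indeed, a layer may be regarded as one site, and its representation is nontrivial because $W$ is odd. In any dimension the gap thus closes along every sequence of such lattices with $W=o(L)$. The corollary gives no information on square tori.

\subsection{Transitions between symmetry-protected phases}
Distinct symmetry-protected phases cannot be joined by a symmetric path that is uniformly gapped in the thermodynamic limit \cite{CGW,Ogata}. Theorem \ref{thm:split} shows how small the gap must become on a finite ring. We treat the standard example. Let $\K=\C^2\otimes\C^2$, label the two qubits at site $x$ by $2x$ and $2x+1$, and let $\sigma^1,\sigma^3$ be Pauli matrices. The trivial and cluster Hamiltonians are
\[
H_0=-\sum_j\sigma^1_j,\qquad H_1=-\sum_j\sigma^3_{j-1}\sigma^1_j\sigma^3_{j+1}.
\]
Both commute with $\prod_x\sigma^1_{2x}$ and with $\prod_x\sigma^1_{2x+1}$.

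\begin{theorem}[Minimum gap along a symmetric path]\label{thm:spt}
Let $(H_s)_{0\le s\le1}$ be a continuous path of $(r,\kappa)$-local Hamiltonians from $H_0$ to $H_1$, each commuting with these two symmetries. Then $\min_s\Delta(H_s)\le C_*r^2\kappa/L$.
\end{theorem}

The path may depend on $L$, break translation invariance, and have any length. The proof is a finite-size version of the selection rule for string order parameters of Pollmann and Turner \cite{PT}.

\section{Appendix}\label{sec:appendix}
Theorems \ref{thm:main} and \ref{thm:spt} are deduced from Theorem \ref{thm:split}, which is deduced from Theorem \ref{thm:cover}. The proof of Theorem \ref{thm:cover} is independent of the others.

\subsection{Proof of Theorem \ref{thm:main}}
Put $\eta=1/50$ and $\ell=\lfloor L/8\rfloor$.

\begin{lemma}\label{lem:small}
Let $H$ be $(r,\kappa)$-local with $\Delta(H)>C_*r^2\kappa/L$ and ground state $\psi$. Then $\ell\ge20r$, and all $\ell$-separated arcs $A,C$ satisfy
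\[
\|\psi_{AC}-\psi_A\otimes\psi_C\|_1\le\eta^2,\qquad\text{and hence}\qquad\psi_{AC}\approx_\eta\psi_A\otimes\psi_C .
\]
\end{lemma}

\begin{proof}
Since $\Delta(H)\le2\|H\|\le2L\kappa$, the hypothesis forces $L\ge160r$. Thus $\ell\ge20r$ and $L\le8.4\,\ell$. By Theorem \ref{thm:split}(b), the square of the trace norm is at most $75^2\cdot8.4/C_*<\eta^4$.
\end{proof}

\subsubsection{Splicing two pure states}
We use the familiar construction of a recovery channel from decoupling \cite{SW} to merge overlapping marginals, in the spirit of \cite{KFM}. What has to be shown is that the merged state is nearly pure, with an error independent of all dimensions.

Let $G$ be a compact group of unitary and antiunitary operators on $\K$. It acts on each tensor power $\K^{\otimes k}$ by $g^{\otimes k}$, and on states by conjugation.

\begin{lemma}[Splicing]\label{lem:splice}
Let $M_0,M_1,E,F,N_0,N_1$ be tensor powers of $\K$. For $i=0,1$, let $\phi^i$ be a $G$-invariant pure state on $M_iEFN_i$. Suppose that
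\begin{align}
\phi^i_{M_iFN_i}&\approx_\eta\phi^i_{M_i}\otimes\phi^i_{FN_i}\qquad(i=0,1),\label{eq:s1}\\
\phi^i_{M_iEN_i}&\approx_\eta\phi^i_{M_iE}\otimes\phi^i_{N_i}\qquad(i=0,1),\label{eq:s2}\\
\phi^0_{EF}&\approx_{2\eta}\phi^1_{EF}.\label{eq:s3}
\end{align}
Then there is a $G$-invariant pure state on $M_0EFN_1$.
\end{lemma}

\begin{proof}
Write $X=M_0E$ and $Y=FN_1$. Identity channels are suppressed.

\emph{Step 1: covariant recovery channels.} Let $\phi$ be a pure state on systems $PQR$ with $\phi_{PR}\approx_\eta\phi_P\otimes\phi_R$. Let $\alpha_{PP'}$ and $\gamma_{RR'}$ purify $\phi_P$ and $\phi_R$. Lemma \ref{lem:uhlmann} gives an isometry $V\colon Q\to P'R'$ with $\|V\phi-\alpha\otimes\gamma\|\le\eta$. Define a channel from $Q$ to $QR$ as follows: apply $V$, discard $R'$, append a new copy of $\gamma_{RR'}$, and apply to $P'R'$ a channel that is a left inverse of $\Ad V$. On input $\phi_{PQ}$, the state before the last operation is within $\eta$ of $\alpha\otimes\gamma$, hence within $2\eta$ of $V\phi$. The output is therefore within $2\eta$ of $\phi$.

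By \eqref{eq:s1} with $i=0$ and \eqref{eq:s2} with $i=1$, we obtain channels $\Phi\colon E\to X$ and $\Psi\colon F\to Y$ such that
\begin{equation}\label{eq:rec}
\Phi(\phi^0_{EFN_0})\approx_{2\eta}\phi^0,\qquad\Psi(\phi^1_{M_1EF})\approx_{2\eta}\phi^1 .
\end{equation}
For $g\in G$, unitary or antiunitary, $\Ad g\circ\Phi\circ\Ad g^{-1}$ is again a channel. Since $\phi^0$ is invariant, its output on $\phi^0_{EFN_0}$ has the same overlap with $\phi^0$ as the output of $\Phi$. The overlap is linear in the channel, so by \eqref{eq:pure} averaging over Haar measure preserves \eqref{eq:rec}. The same holds for $\Psi$. We may thus assume that both channels are covariant. Then
\[
\tau:=(\Phi\otimes\Psi)(\phi^0_{EF})
\]
is a $G$-invariant state on $XY$. Let $\Xi$ be a purification of $\tau$ on $XYQ$.

\emph{Step 2: $Q$ is nearly independent of $X$, and nearly independent of $Y$.} Let $J\colon F\to YZ$ be a Stinespring isometry for $\Psi$. By \eqref{eq:rec} and \eqref{eq:factor}, $\Ad J(\phi^1_{M_1EF})\approx_{2\eta}\phi^1\otimes\gamma$ for some state $\gamma$ on $Z$. Trace out $M_1$, use \eqref{eq:s3}, and apply $\Phi$. This gives
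\[
\Theta:=(\Phi\otimes\Ad J)(\phi^0_{EF})\approx_{4\eta}\Phi(\phi^1_{EY})\otimes\gamma .
\]
Tracing out $Z$ shows that $\tau\approx_{4\eta}\Phi(\phi^1_{EY})$, so $\Theta\approx_{8\eta}\tau\otimes\gamma$. On the other hand, the first relation in \eqref{eq:rec} gives $\Theta\approx_{2\eta}\Ad J(\phi^0_{XF})$. Hence the pure state $J\phi^0$ on $XYZN_0$ satisfies
\begin{equation}\label{eq:ten}
(J\phi^0)_{XYZ}\approx_{10\eta}\tau\otimes\gamma .
\end{equation}
Let $\hat\gamma_{ZZ'}$ purify $\gamma$. By Lemma \ref{lem:uhlmann}, some isometry $N_0\to QZ'$ takes $J\phi^0$ to within $10\eta$ of $\Xi\otimes\hat\gamma$. So $\Xi_{XQ}$ is within $10\eta$ of the image of $\phi^0_{XN_0}$ under a channel acting on $N_0$ alone. By \eqref{eq:s2} with $i=0$,
\begin{equation}\label{eq:XQ}
\Xi_{XQ}\ \text{is within $11\eta$ of a product state.}
\end{equation}
Now repeat the argument with the exchanges $0\leftrightarrow1$, $M\leftrightarrow N$, $E\leftrightarrow F$ and $\Phi\leftrightarrow\Psi$. The analogue of \eqref{eq:ten} holds with $(\Phi\otimes\Psi)(\phi^1_{EF})$ in place of $\tau$. By \eqref{eq:s3} it also holds for $\tau$ itself, with error $12\eta$. Using \eqref{eq:s1} with $i=1$, we conclude that
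\begin{equation}\label{eq:YQ}
\Xi_{YQ}\ \text{is within $13\eta$ of a product state.}
\end{equation}

\emph{Step 3: $\tau$ is nearly pure.} Let $\alpha_X\otimes\pi_Q$ be the product state in \eqref{eq:XQ}, and let $\hat\alpha_{XX'}$ and $\hat\pi_{QQ'}$ purify its factors. Some isometry $Y\to X'Q'$ takes $\Xi$ to within $11\eta$ of $\hat\alpha\otimes\hat\pi$. The resulting marginal on $QQ'$ is within $11\eta$ of $\hat\pi$. It is the image of $\Xi_{YQ}$ under a channel on $Y$, so by \eqref{eq:YQ} it is also within $13\eta$ of a product state.

The overlap of $\hat\pi$ with any product state is at most $\|\pi\|$, by the Schmidt decomposition. Hence \eqref{eq:pure} gives $2-2\|\pi\|^{1/2}\le(24\eta)^2$, which says that $\pi$ is within $24\eta$ of its top eigenvector. Since $\Xi_Q\approx_{11\eta}\pi$, the state $\Xi_Q$ is within $35\eta=0.7$ of a pure state. Therefore
\[
\|\tau\|=\|\Xi_Q\|\ge\big(1-0.7^2/2\big)^2>\tfrac12 .
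\]
The largest eigenvalue of $\tau$ is thus simple, and its eigenprojection is $G$-invariant.
\end{proof}

\subsubsection{Removing one site}
\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that \eqref{eq:main} fails. Then the ground state $\psi$ is unique and Lemma \ref{lem:small} applies. As a state, $\psi$ is invariant under translation and under the compact group $G$ obtained by closing $\{e^{it}u_g:t\in\mathbb R,\ g\in\Gamma\}$.

For $i=0,1$, divide the ring into six consecutive arcs
\[
M_i,\ E',\ F',\ N_i,\ F'',\ E''\qquad\text{of lengths}\qquad\ell+i,\ \ell,\ \ell,\ L-5\ell-i,\ \ell,\ \ell .
\]
Identify the arcs $E',F',F'',E''$ of the first division with those of the second by translating each one, and put $E=E'E''$ and $F=F'F''$. The two divisions turn $\psi$ into invariant pure states $\phi^i$ on $M_iEFN_i$.

The arcs $M_i$ and $F'N_iF''$ are $\ell$-separated, which gives \eqref{eq:s1}. So are $E''M_iE'$ and $N_i$, which gives \eqref{eq:s2}. The arcs $E'F'$ and $F''E''$ are $\ell$-separated as well, and by translation invariance their individual marginals do not depend on $i$. Thus $\phi^0_{EF}$ and $\phi^1_{EF}$ are within $\eta$ of the same product state, which gives \eqref{eq:s3}. Lemma \ref{lem:splice} now provides an invariant pure state on $M_0EFN_1=\K^{\otimes(L-1)}$.

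For $k=L$ and $k=L-1$ we therefore have a unit vector $\xi_k$ and phases $\chi_k(g)$ with $u_g^{\otimes k}\xi_k=\chi_k(g)\xi_k$. Put $s(g)=1$ if $u_g$ is unitary and $s(g)=-1$ otherwise. Applying $u_g^{\otimes k}u_{g'}^{\otimes k}$ to $\xi_k$ gives
\[
\chi_k(g)\,\chi_k(g')^{s(g)}=\omega(g,g')^k\,\chi_k(gg').
\]
The phases $c_g=\chi_{L-1}(g)/\chi_L(g)$ then satisfy
\[
(c_gu_g)(c_{g'}u_{g'})=c_g\,c_{g'}^{s(g)}\,\omega(g,g')\,u_{gg'}=c_{gg'}u_{gg'} .
\]
This contradicts the nontriviality of $u$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:split}}
\begin{proof}
(a) We may assume that $\lambda_1(H)=0$. Put $t=(10\kappa\Delta/n)^{1/2}$. We show that the trace norm is at most $16t/\Delta$, which suffices because $16\sqrt{10}<51$. This is trivial if $t>\Delta/8$, so let $t\le\Delta/8$.

Let $O$ be a Hermitian operator on $AC$ with $\|O\|\le1$, and put
\[
o_1=\tr(O\,\psi_{AC}),\qquad o_0=\tr\big(O(\psi_A\otimes\psi_C)\big).
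\]
Regard $AC$ as a single site. Then $\tilde H=H-tO$ is a $\kappa$-chain on a cycle of $n$ sites, in which $-tO$ is part of an on-site term. Its $q$-fold cover consists of $q$ copies $H_1,\dots,H_q$ of the open chain, coupled only through $O$:
\[
\tilde H^{(q)}=\sum_{m\in\Z/q\Z}K_m,\qquad K_m=\tfrac12(H_m+H_{m+1})-t\,O_{A_{m+1}C_m}.
\]
For $q\ge2$, the operator $K_m$ acts on two distinct copies. On these two copies we apply Lemma \ref{lem:temple} with the trial vector $\psi\otimes\psi$. Its Rayleigh quotient is $-to_0\le t$ and its residual has norm at most $t$. By Weyl's inequality, $\lambda_2(K_m)\ge\Delta/2-t$. Since $\Delta/2-2t\ge\Delta/4$,
\[
\lambda_1(K_m)\ge-to_0-\frac{4t^2}{\Delta}.
\]
Theorem \ref{thm:cover} now gives
\[
-to_1=\langle\psi,\tilde H\psi\rangle\ge\lambda_1(\tilde H)\ge-to_0-\frac{4t^2}{\Delta}-\frac{40\kappa}{n}=-to_0-\frac{8t^2}{\Delta}.
\]
Thus $o_1-o_0\le8t/\Delta$. The supremum of the left side over $O$ is the trace norm.

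(b) Let $n$ be the even one of $\lfloor\ell/r\rfloor$ and $\lfloor\ell/r\rfloor+1$. Then $n\ge20$ and $n\ge20\ell/(21r)$. Divide each of the two arcs between $A$ and $C$ into $n-1$ consecutive blocks of at least $r$ sites, numbered starting from $A$. Form a path whose site $0$ is $A$, whose site $n$ is $C$, and whose site $k$, for $0<k<n$, is the union of the two blocks numbered $k$.

An arc of $r+1$ original sites cannot contain a whole block together with a site on each side of it. So each term $h_x$ acts on one new site or on two adjacent ones. At most $2r$ terms join a given adjacent pair. Hence $H$ is a $2r\kappa$-chain on this path, and (a) gives the claim because $51\sqrt{2.1}<75$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:cover}}
Subtracting $E$ from $v_1$, we may assume that $H^{(q)}\ge0$ for all $q\ge2$. Let $d_x=\dim\K_x$ and $D=d_1\cdots d_n$. Write
\[
h_x=\sum_{a\ge1}c_{x,a}\,P_{x,a}\otimes Q_{x,a},\qquad c_{x,a}\ge0,\quad\sum_ac_{x,a}\le\kappa,\quad\|P_{x,a}\|,\|Q_{x,a}\|\le1,
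\]
and set $P_{x,0}=Q_{x,0}=1$. On the $q$-fold cover, with $V=\sum_xv_x$, define
\[
F_q(w)=e^{-wV}G_0(w)G_1(w),\qquad G_p(w)=\prod_{x\equiv p\ (\mathrm{mod}\ 2)}(1-wh_x),\qquad w\in\C .
\]

\subsubsection{The transfer matrix}
Fix an integer $N\ge1$, and for $z\in\C$ put $w=z/N$. Expand every factor $1-wh_x$ in $F_q(w)^N$ using the decomposition above. A term of the expansion is specified by a \emph{history} $\gamma=(\gamma_1,\dots,\gamma_N)$ of indices on each bond $x$. Such a history has the weight
\[
m_x(\gamma)=\prod_{s:\,\gamma_s\ne0}(-w\,c_{x,\gamma_s}).
\]
The trace of each term factorizes over the sites. If the bonds $x-1$ and $x$ carry the histories $\alpha$ and $\gamma$, then site $x$ contributes
\[
t_x(\alpha,\gamma)=\tr\prod_{s=1}^N\big(e^{-wv_x}R_s\big),\qquad
R_s=\begin{cases}P_{x,\gamma_s}Q_{x-1,\alpha_s},&x\text{ even},\\ Q_{x-1,\alpha_s}P_{x,\gamma_s},&x\text{ odd}.\end{cases}
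\]
Regard $t_x$ as a matrix and $m_x$ as a diagonal matrix. Since $n$ is even, these matrices have period $n$ in $x$. The square matrix $T(z)=t_1m_1t_2m_2\cdots t_nm_n$ is entire in $z$, does not depend on $q$, and satisfies
\begin{equation}\label{eq:trace}
\tr T(z)^q=\tr F_q(z/N)^N\qquad(q\ge1).
\end{equation}
Let $\mu_1(z),\mu_2(z),\dots$ be its eigenvalues, with algebraic multiplicity, in order of decreasing modulus. For $j$ up to the size of $T$, put
\[
f_j(z)=\frac1j\sum_{i=1}^j\log|\mu_i(z)|=\frac1j\log\spr\Lambda^jT(z),
\]
where $\Lambda^j$ denotes the $j$th exterior power. By Lemma \ref{lem:ves}, $f_j$ is subharmonic or identically $-\infty$. Moreover $\log|\mu_j|\le f_j\le f_1$.

\subsubsection{A bound on the imaginary axis}
Let $z=iy$ with $y$ real. Then $e^{-wv_x}$ is unitary, so $|t_x(\alpha,\gamma)|\le d_x$. Also
\[
\sum_\gamma|m_x(\gamma)|\le(1+\kappa|y|/N)^N\le e^{\kappa|y|}.
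\]
Choose a diagonal square root of each $m_x$, periodically in $x$. The matrices $S_x=m_{x-1}^{1/2}t_xm_x^{1/2}$ satisfy $\|S_x\|_2\le d_xe^{\kappa|y|}$, and $S_1\cdots S_n$ has the same eigenvalues as $T(iy)$. The norm of $\Lambda^jS_x$ is the product of the $j$ largest singular values of $S_x$. By the inequality of arithmetic and geometric means, it is at most $(\|S_x\|_2^2/j)^{j/2}$. Since $\Lambda^j$ is multiplicative,
\begin{equation}\label{eq:axis}
f_j(iy)\le\log D+n\kappa|y|-\frac n2\log j .
\end{equation}

\subsubsection{A bound in the right half-plane}
For small $|w|$, put $\tilde h_x=h_x(1-wh_x)^{-1}$. Differentiating the definition of $F_q$ gives $F_q'(w)=-K(w)F_q(w)$, where
\[
K(w)=V+\sum_{x\text{ even}}e^{-wV}\tilde h_xe^{wV}+\sum_{x\text{ odd}}e^{-wV}G_0(w)\,\tilde h_x\,G_0(w)^{-1}e^{wV}.
\]
In the summand indexed by $x$, all factors cancel except those acting within the sites $x-1,\dots,x+2$. This summand is holomorphic near $w=0$ and equals $h_x$ there. Up to translation there are only $n$ different summands. Hence there are constants $w_0,C_0>0$, depending on $H$ but not on $q$, such that
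\[
\|K(w)-H^{(q)}\|\le C_0q|w|\qquad(|w|\le w_0).
\]
Let $q\ge2$, $\re w\ge0$ and $|w|\le w_0$. For a vector $\xi$ put $\xi_s=F_q(sw)\xi$, $0\le s\le1$. As $H^{(q)}\ge0$,
\[
\frac{d}{ds}\|\xi_s\|^2=-2\re\langle\xi_s,wK(sw)\xi_s\rangle\le2C_0q|w|^2\|\xi_s\|^2 .
\]
Thus $\|F_q(w)\|\le e^{C_0q|w|^2}$, and \eqref{eq:trace} gives $|\tr T(z)^q|\le D^qe^{C_0q|z|^2/N}$.

For any matrix $T$ one has $\spr T=\limsup_q|\tr T^q|^{1/q}$, because $\sum_q\zeta^q\tr T^q$ has a pole at the reciprocal of each nonzero eigenvalue. We conclude that
\begin{equation}\label{eq:half}
f_j(z)\le f_1(z)\le\log D+\frac{C_0|z|^2}{N}\qquad(\re z\ge0,\ |z|\le Nw_0).
\end{equation}

\subsubsection{Interpolation}
Fix $\beta>0$ and let $\Omega=\{z:\re z>0,\ |z|<10\beta\}$. For all large $N$, \eqref{eq:half} shows that $g_j:=f_j-\log D-1$ is nonpositive on $\overline\Omega$ for every $j$. For $j\ge2$ put
\[
a=\min\Big\{\beta,\frac{\log j}{4\kappa}\Big\},\qquad b=\frac n4\log j .
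\]
By \eqref{eq:axis}, $g_j\le-b$ on the segment $[-ia,ia]$. The harmonic measure of this segment in the right half-plane is
\[
p(z)=\frac1\pi\int_{-a}^a\frac{\re z}{|z-iy|^2}\,dy .
\]
It lies between $0$ and $1$ and tends to $0$ at the other points of the imaginary axis. On $|z|=10\beta$ we have $p\le2a/(9\pi\beta)\le a/(10\beta)$. So $g_j+b\,(p-a/(10\beta))$ has nonpositive upper limit at every boundary point of $\Omega$. By the maximum principle it is nonpositive in $\Omega$. Since $p(\beta)=\frac2\pi\arctan(a/\beta)\ge a/(2\beta)$,
\[
g_j(\beta)\le-\frac{2ab}{5\beta}=-\min\Big\{\frac{n\log j}{10},\ \frac{n\log^2j}{40\kappa\beta}\Big\}.
\]
Put $B=40\kappa\beta/n$. The first entry of the minimum is at least $2\log j$, because $n\ge20$. The second is $(\log j)^2/B\ge2\log j-B$. Hence
\[
|\mu_j(\beta)|\le De^{1+B}j^{-2}.
\]
This also holds for $j=1$, since $g_1(\beta)\le0$. Summing over $j$ and using \eqref{eq:trace} with $q=1$, we find $|\tr F_1(\beta/N)^N|\le2De^{1+B}$ for all large $N$.

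As $F_1(w)=1-wH+O(|w|^2)$, we have $F_1(\beta/N)^N\to e^{-\beta H}$ when $N\to\infty$. Therefore
\[
e^{-\beta\lambda_1(H)}\le\tr e^{-\beta H}\le2D\,e^{1+40\kappa\beta/n}.
\]
Letting $\beta\to\infty$ gives $\lambda_1(H)\ge-40\kappa/n$.\qed

\subsection{Proof of Theorem \ref{thm:spt}}
\begin{proof}
Suppose that $\Delta(H_s)>C_*r^2\kappa/L$ for all $s$. Then Lemma \ref{lem:small} applies to every ground state $\psi_s$, with $\eta=1/50$ and $\ell=\lfloor L/8\rfloor$. We attach to $\psi_s$ a sign that is locally constant in $s$ and differs at the two endpoints.

Choose arcs $B_1,B_2,B_3,B_4$ in cyclic order, each of length $\ell$ and pairwise $\ell$-separated. Let $I$ be the arc from the middle of $B_1$ through $B_2$ to the middle of $B_3$. Let $I'$ be the arc from the middle of $B_4$ through $B_1$ to the middle of $B_2$. Define the commuting involutions
\[
P=\prod_{x\in I}\sigma^1_{2x},\qquad P'=\prod_{x\in I'}\sigma^1_{2x+1}.
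\]
Fix $s$ and write $\psi=\psi_s$. For a unitary $W$ on $B_1B_3$, put $W^\sharp=P'WP'$, which also acts on $B_1B_3$, and put $\nu(W)=\langle W\psi,W^\sharp\psi\rangle$. Call $W$ \emph{$\delta$-admissible} if $\|W\psi-e^{it}P\psi\|\le\delta$ for some real $t$.

The complement of $B_1\cup B_3$ consists of two $\ell$-separated arcs, $A\subset I$ and $C$ disjoint from $I$. The marginal $\psi_A$ is invariant under the symmetries. Hence $(P\psi)_{AC}$ and $\psi_{AC}$ are both within $\eta$ of $\psi_A\otimes\psi_C$. By Lemma \ref{lem:uhlmann} there is a unitary $W_0$ on $B_1B_3$ with $\|W_0\psi-P\psi\|\le2\eta$. Likewise there is a unitary $W'$ on $B_2B_4$ with $\|W'\psi-P'\psi\|\le2\eta$.

The unitary $U=W'^*P'$ satisfies $\|U\psi-\psi\|\le2\eta$ and $UW=W^\sharp U$ for every $W$ on $B_1B_3$. Therefore $\|W^\sharp\psi-UW\psi\|\le2\eta$. With $\mu=\langle P\psi,UP\psi\rangle$, it follows that
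\begin{equation}\label{eq:nu}
|\nu(W)-\mu|\le2\eta+2\delta\qquad\text{for every $\delta$-admissible $W$.}
\end{equation}

Next let $Y=W_0^*W_0^\sharp$ and $Z=W'^*PW'P$, which are unitaries on $B_1B_3$ and on $B_2B_4$ respectively. Consecutive vectors in the list
\[
W_0^\sharp\psi,\qquad UW_0\psi,\qquad UP\psi=W'^*PP'\psi,\qquad ZP\psi,\qquad ZW_0\psi=W_0Z\psi
\]
differ by at most $2\eta$. So $\|Y\psi-Z\psi\|\le8\eta$, and $|\langle\psi,Y^*Z\psi\rangle|\ge1-32\eta^2$.

Splitting off one arc at a time with Lemma \ref{lem:small} shows that $\psi_{B_1B_2B_3B_4}$ is within $3\eta^2$ in trace norm of the product of its four marginals. The state $\psi_{B_1B_3}\otimes\psi_{B_2B_4}$ is within $2\eta^2$ of the same product. Consequently
\[
|\nu(W_0)|=|\langle\psi,Y\psi\rangle|\ge1-37\eta^2 .
\]
Thus $W_0^\sharp\psi$ is within $\sqrt{74}\,\eta\le9\eta$ of a phase times $W_0\psi$, and $W_0^\sharp$ is $11\eta$-admissible. Since $\nu(W_0^\sharp)=\overline{\nu(W_0)}$, two applications of \eqref{eq:nu} give $|\im\nu(W_0)|\le15\eta$. Hence $|\re\nu(W_0)|\ge1-37\eta^2-15\eta>0.6$.

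By \eqref{eq:nu}, every $3\eta$-admissible $W$ has $|\nu(W)-\nu(W_0)|\le14\eta<0.3$. So $\re\nu(W)$ is nonzero and has the same sign for all such $W$. Call this sign $\iota(s)$. The ground state projection is continuous in $s$, so $W_0$ remains $3\eta$-admissible at nearby parameters and $\nu(W_0)$ varies continuously. Thus $\iota$ is locally constant, and hence constant on $[0,1]$.

At $s=0$ we have $P\psi=\psi$, so $W=1$ is admissible and $\iota(0)=1$. At $s=1$, write $I=[x,y]$. Multiplying the relations $\sigma^3_{j-1}\sigma^1_j\sigma^3_{j+1}\psi=\psi$ over $j=2x,2x+2,\dots,2y$ gives $P\psi=W\psi$ with $W=\sigma^3_{2x-1}\sigma^3_{2y+1}$. The first factor of $W$ acts in $B_1\subset I'$, and the second acts in $B_3$, which is disjoint from $I'$. Therefore $W^\sharp=-W$ and $\iota(1)=-1$, a contradiction.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{Affleck86} I. Affleck, \emph{Universal term in the free energy at a critical point and the conformal anomaly}, Phys. Rev. Lett. \textbf{56} (1986), 746--748.
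\bibitem{Affleck88} I. Affleck, \emph{Spin gap and symmetry breaking in CuO$_2$ layers and other antiferromagnets}, Phys. Rev. B \textbf{37} (1988), 5186--5192.
\bibitem{AL} I. Affleck and E. H. Lieb, \emph{A proof of part of Haldane's conjecture on spin chains}, Lett. Math. Phys. \textbf{12} (1986), 57--69.
\bibitem{AKLV} I. Arad, A. Kitaev, Z. Landau and U. Vazirani, \emph{An area law and sub-exponential algorithm for 1D systems}, arXiv:1301.1162.
\bibitem{BCN} H. W. J. Bl\"ote, J. L. Cardy and M. P. Nightingale, \emph{Conformal invariance, the central charge, and universal finite-size amplitudes at criticality}, Phys. Rev. Lett. \textbf{56} (1986), 742--745.
\bibitem{CGW} X. Chen, Z.-C. Gu and X.-G. Wen, \emph{Classification of gapped symmetric phases in one-dimensional spin systems}, Phys. Rev. B \textbf{83} (2011), 035107.
\bibitem{Hastings04} M. B. Hastings, \emph{Lieb--Schultz--Mattis in higher dimensions}, Phys. Rev. B \textbf{69} (2004), 104431.
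\bibitem{Hastings07} M. B. Hastings, \emph{An area law for one-dimensional quantum systems}, J. Stat. Mech. (2007), P08024.
\bibitem{HK} M. B. Hastings and T. Koma, \emph{Spectral gap and exponential decay of correlations}, Comm. Math. Phys. \textbf{265} (2006), 781--804.
\bibitem{KS} A. Kapustin and N. Sopenko, \emph{Anomalous symmetries of quantum spin chains and a generalization of the Lieb--Schultz--Mattis theorem}, arXiv:2401.02533.
\bibitem{KFM} K. Kato, F. Furrer and M. Murao, \emph{Information-theoretical analysis of topological entanglement entropy and multipartite correlations}, Phys. Rev. A \textbf{93} (2016), 022317.
\bibitem{Kato} T. Kato, \emph{On the upper and lower bounds of eigenvalues}, J. Phys. Soc. Japan \textbf{4} (1949), 334--339.
\bibitem{LSM} E. Lieb, T. Schultz and D. Mattis, \emph{Two soluble models of an antiferromagnetic chain}, Ann. Physics \textbf{16} (1961), 407--466.
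\bibitem{Matsui} T. Matsui, \emph{Boundedness of entanglement entropy and split property of quantum spin chains}, Rev. Math. Phys. \textbf{25} (2013), 1350017.
\bibitem{NS} B. Nachtergaele and R. Sims, \emph{A multi-dimensional Lieb--Schultz--Mattis theorem}, Comm. Math. Phys. \textbf{276} (2007), 437--472.
\bibitem{Ogata} Y. Ogata, \emph{A $\Z_2$-index of symmetry protected topological phases with time reversal symmetry for quantum spin chains}, Comm. Math. Phys. \textbf{374} (2020), 705--734.
\bibitem{OTT} Y. Ogata, Y. Tachikawa and H. Tasaki, \emph{General Lieb--Schultz--Mattis type theorems for quantum spin chains}, Comm. Math. Phys. \textbf{385} (2021), 79--99.
\bibitem{OT} Y. Ogata and H. Tasaki, \emph{Lieb--Schultz--Mattis type theorems for quantum spin chains without continuous symmetry}, Comm. Math. Phys. \textbf{372} (2019), 951--962.
\bibitem{OYA} M. Oshikawa, M. Yamanaka and I. Affleck, \emph{Magnetization plateaus in spin chains: ``Haldane gap'' for half-integer spins}, Phys. Rev. Lett. \textbf{78} (1997), 1984--1987.
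\bibitem{PT} F. Pollmann and A. M. Turner, \emph{Detection of symmetry-protected topological phases in one dimension}, Phys. Rev. B \textbf{86} (2012), 125441.
\bibitem{SW} B. Schumacher and M. D. Westmoreland, \emph{Approximate quantum error correction}, Quantum Inf. Process. \textbf{1} (2002), 5--12.
\bibitem{Suzuki} M. Suzuki, \emph{Transfer-matrix method and Monte Carlo simulation in quantum spin systems}, Phys. Rev. B \textbf{31} (1985), 2957--2965.
\bibitem{Tasaki} H. Tasaki, \emph{The Lieb--Schultz--Mattis theorem: a topological point of view}, in The Physics and Mathematics of Elliott Lieb, vol.~2, EMS Press, 2022, 405--446.
\bibitem{Temple} G. Temple, \emph{The theory of Rayleigh's principle as applied to continuous systems}, Proc. Roy. Soc. London Ser. A \textbf{119} (1928), 276--293.
\bibitem{Uhlmann} A. Uhlmann, \emph{The ``transition probability'' in the state space of a $*$-algebra}, Rep. Math. Phys. \textbf{9} (1976), 273--279.
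\bibitem{Vesentini} E. Vesentini, \emph{On the subharmonicity of the spectral radius}, Boll. Un. Mat. Ital. (4) \textbf{1} (1968), 427--429.
\bibitem{WPVZ} H. Watanabe, H. C. Po, A. Vishwanath and M. Zaletel, \emph{Filling constraints for spin-orbit coupled insulators in symmorphic and nonsymmorphic crystals}, Proc. Natl. Acad. Sci. USA \textbf{112} (2015), 14551--14556.
\bibitem{Watrous} J. Watrous, \emph{The Theory of Quantum Information}, Cambridge University Press, 2018.
\bibitem{YO} Y. Yao and M. Oshikawa, \emph{Twisted boundary condition and Lieb--Schultz--Mattis ingappability for discrete symmetries}, Phys. Rev. Lett. \textbf{126} (2021), 217201.
\end{thebibliography}

\end{document}
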